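# The equivariant cohomology of a point: a Quillen theorem, Hilbert's fourteenth problem, and slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group $G$ we determine the $RO(G)$-graded cohomology ring of a point up to uniform $F$-isomorphism. The answer is an explicit ring of polynomials on the elementary abelian subquotients of $G$. For $(\mathbb Z/p)^r$ it is essentially the Cox ring of projective space blown up at all its $\mathbb F_p$-points. It follows that, at every prime, the mod $p$ cohomology of a point can fail to be finitely generated modulo nilpotents. For every $G$ and every $V\in RO(G)$, we also determine exactly which slices of $\Sigma^VH\underline{\mathbb F}_p$ are nonzero, and the exact range of the slices of $\Sigma^VH\underline{\mathbb Z}$.

## 1. Introduction

Slone [Sl] computed the slices of $\Sigma^{\pm n}H\underline{\mathbb Z}$ for the Klein four-group. The general problem is to understand $\Sigma^VH\underline A$, with $A=\mathbb Z$ or $\mathbb F_p$, for all finite groups $G$ and all $V\in RO(G)$. Its core is the cohomology of a point: the $m|G|$-slice is $\Sigma^{m\rho}H\underline M$, where $\rho$ is the regular representation and $\underline M(G/G)=H_G^{V-m\rho}(\mathrm{pt};\underline A)$.

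### Previous results

- **The full ring** has been computed for particular groups, including cyclic groups [DH, Z] and $C_p\times C_p$ [DV, GK1]. Holler and Kriz [HK] give a chain complex for its additive structure when $G=(\mathbb Z/2)^r$.
- **The positive cone**, that is, the homology of actual representation spheres, is understood for elementary abelian groups [HK, HS, BG]. Gómez and Miller [GM] proved that it is finitely generated for all $G$.
- **The tensor-triangular spectrum** of permutation modules is a colimit over elementary abelian subquotients, by Balmer and Gallauer [BG]. It is the Proj of a subring of the positive cone [GM]. These results do not describe the ring in degrees of mixed sign, where [BG] remarks that elements "tend to be nilpotent".
- **Slices** of suspensions have been computed for cyclic $p$-groups, $C_2\times C_2$ and $Q_8$ [Y, GY, Sl, GS]. For general $G$, Wilson [W] describes the categories of slices. Ghosh and Kumar [GK2] express the two extreme slice degrees through connectivities of geometric fixed points, which they evaluate for $C_2\times C_2$.

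### Statement of results

Fix a prime $p$, and put $k=\mathbb F_p$ and $H=H\underline k$. Except in Theorem C and §7, a *representation* is real if $p=2$ and complex if $p$ is odd, and $\dim$ is taken over that field. Put $\nu=1$ or $2$ accordingly. Let $\Lambda$ be the group of virtual representations, with basis of irreducibles $1,V_1,\dots,V_n$. We study the commutative ring
$$R=\bigoplus_{V\in\Lambda}R_V,\qquad R_V=H_G^V(\mathrm{pt};\underline k)=\pi_0^G(S^V\wedge H).$$
The square of any class with degree in $RO(G)$ lies in $R$.

A *section* $P/K$ is a pair $K\trianglelefteq P$ of $p$-subgroups of $G$ with $P/K$ elementary abelian, possibly trivial. For an elementary abelian group $E$, identify its characters with $E^*=\operatorname{Hom}(E,k)$, and put $\operatorname{Pol}(E)=\operatorname{Sym}(E^*)$. Euler classes identify $\operatorname{Pol}(E)$ with a subring of $H^*(E;k)$, and with $H^*(E;k)$ modulo nilpotents.

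**Definition.** Let $Q_V$ consist of the families $f=(f_{P/K})$, indexed by sections, where $f_{P/K}\in\operatorname{Pol}(P/K)$ is a form of degree $\dim V^K$, subject to two conditions.

**(Q1)** The family is compatible with conjugation in $G$, and with restriction from $P/K$ to $P'/K$ for $K\le P'\le P$.

**(Q2)** Let $0\ne l\in P/K$ generate $J/K$, and write $V^K|_{P/K}=\sum m_\chi\chi$. Then
$$f_{P/K}(v+tl)=f_{P/J}(\bar v)\prod_{\chi(l)\ne0}\bigl(\chi(l)t\bigr)^{m_\chi}+\bigl(\text{terms of degree}<\dim V^K-\dim V^J\text{ in }t\bigr).$$

Thus $f_{P/K}$ vanishes to order at least $\dim V^J$ at $l$, and $f_{P/J}$ is its normalized Taylor term of that order. Componentwise multiplication makes $Q=\bigoplus_V Q_V$ a reduced ring. Taking $K$-fixed points and then passing to the cohomology of $P/K$ defines a ring map $\theta:R\to Q$ (§§2–3).

**Theorem A.** *For every finite group $G$, the kernel of $\theta:R\to Q$ is a nilpotent ideal, and there is a power $q$ of $p$ such that $f^q\in\theta(R)$ for all $f\in Q$.*

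This is the $RO(G)$-graded counterpart of Quillen's theorem [Q]. Corollary 10 gives the version with integer coefficients.

**Theorem B.**

(a) *For $G=E=(\mathbb Z/p)^r$, the group $Q_V$ is the space of forms of degree $\dim V$ that vanish to order at least $\dim V^{\langle l\rangle}$ at every $0\neq l\in E$.*

(b) *Suppose $G$ has a quotient $(\mathbb Z/p)^r$, where either $r\ge9$, or $p\ge5$ and $r\ge3$. Then the $RO(G)$-graded ring $H_G^\star(\mathrm{pt};\underline{\mathbb F}_p)$ is not finitely generated modulo nilpotents.*

So the cohomology of a point contains the interpolation problem behind Nagata's counterexample to Hilbert's fourteenth problem. We will also see that, for $(\mathbb Z/p)^r$, it encodes the effective cone of the moduli space $\overline M_{0,r+1}$.

In contrast, the set of nonzero slices has a simple description. We use the regular slice filtration and real dimensions. Write $d(K)$ for the minimal number of generators of $K$.

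**Theorem C.** *Let $G$ be any finite group and $V\in RO(G)$.*

(a) *The $n$-slice of $\Sigma^VH\underline{\mathbb F}_p$ is nonzero if and only if $n=\dim V$, or there is a $p$-subgroup $K\ne1$ of order dividing $n$ such that*
$$|K|\dim V^K\le n<\dim V\qquad\text{or}\qquad \dim V<n\le |K|\bigl(\dim V^K-d(K)-1\bigr).$$

(b) *Let $K$ range over the nontrivial subgroups of prime-power order. The lowest and highest nonzero slices of $\Sigma^VH\underline{\mathbb Z}$ have degrees*
$$\min_K\{\dim V,\ |K|\dim V^K\}\qquad\text{and}\qquad\max_K\{\dim V,\ |K|(\dim V^K-d(K)-2)\}.$$

We do not compute the nilpotent ideal in Theorem A, nor the homotopy of every individual slice.

## 2. The map $\theta$

For a finite based $G$-CW complex $X$, let $C(X)$ be its reduced cellular chain complex over $k$. We use the standard equivalence between compact $H$-modules and the homotopy category of bounded complexes of summands of finite permutation modules (see [F]). It identifies $R_{T-T'}$ with the homotopy classes of $G$-chain maps $C(S^{T'})\to C(S^T)$, and products with tensor products. In particular, $\widetilde H_i^G(S^T)=H_i(C(S^T)^G)$. Automorphisms of our representations have degree $1$ in $k$, so no signs or choices of isomorphism enter.

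Let $K$ be a $p$-subgroup and $WK=N_G(K)/K$. The Brauer construction $\Psi^K$ sends a permutation module $k[Z]$ to $k[Z^K]$. On an equivariant map it keeps the matrix entries between $K$-fixed basis elements. It is a tensor functor, and $\Psi^KC(X)=C(X^K)$; see [BG].

For $x\in R_V$, apply $\Psi^K$, pass to Borel cohomology, and use the Thom isomorphism. This gives a class
$$x_K\in H^{\nu\dim V^K}(WK;k).$$
Define $\theta(x)_{P/K}$ to be the restriction of $x_K$ to $P/K$, modulo nilpotents. This is multiplicative, and it satisfies (Q1) by naturality. Lemma 2 verifies (Q2).

Call $V$ *positive* if each nontrivial irreducible has multiplicity at least $0$ in $V$.

## 3. Elementary abelian groups

Let $E$ be elementary abelian and $\chi$ a nontrivial character. The complex $C(S^\chi)$ has $k$ in degree $0$, and $k[E/\ker\chi]$ in degrees $1,\dots,\nu$. The sum of the cells in any one degree is an invariant cycle.

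Call these cycles $a_\chi$ in degree $0$, $u_\chi$ in degree $\nu$, and, for odd $p$, $c_\chi$ in degree $1$. Their Borel images are respectively $\chi$, $1$, and a generator $\xi$ of $H^1(E/\ker\chi;k)$. For $p=2$, omit all terms involving $c_\chi$ below.

The first lemma is known (compare [HK, HS, BG]). We include a proof that covers all primes.

**Lemma 1.** *Let $T=\chi_1+\dots+\chi_d$ with each $\chi_i$ nontrivial. Then $\widetilde H_*^E(S^T)$ is spanned by the products $z_1\cdots z_d$ with $z_i\in\{a_{\chi_i},c_{\chi_i},u_{\chi_i}\}$. The Borel map $\beta:\widetilde H_i^E(S^T)\to H^{\nu d-i}(E;k)$ is injective.*

*Proof.* Induct on $|E|$ and $d$; the case $d=0$ is clear. Write $T=T'+\chi$ and $K=\ker\chi$. By induction, the restriction $\widetilde H_*^E(S^{T'})\to\widetilde H_*^K(S^{T'})$ is onto, because the spanning products lift.

Filter $(C(S^{T'})\otimes C(S^\chi))^E$ by the skeleta of $S^\chi$. The subquotients are $C(S^{T'})^E$ and shifts of $C(S^{T'})^K$. For an invariant cycle $y$, the leading term of $yc_\chi$ or $yu_\chi$ is $\operatorname{res}y$. Removing leading terms successively, we can write any class as
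$$y_0a_\chi+y_1c_\chi+y_2u_\chi .$$
This proves the spanning claim.

Suppose the Borel image $\chi\beta(y_0)\pm\xi\beta(y_1)+\beta(y_2)$ vanishes. Restriction to $K$ and induction give $\operatorname{res}y_2=0$. The leading term is then a boundary, so we may take $y_2=0$. Now write $H^*(E)\cong H^*(K)\otimes H^*(E/K)$. The coefficient of $\xi$ gives $\operatorname{res}y_1=0$, so we may also take $y_1=0$. Finally, $\chi$ is not a zero divisor, so $y_0=0$. ∎

For $B\le E$, the components at $E/B$ are
$$\bigl(\theta(a_\chi)_{E/B},\ \theta(u_\chi)_{E/B}\bigr)=\begin{cases}(\chi,1)&\text{if }\chi|_B=0,\\(1,0)&\text{if }\chi|_B\ne0.\end{cases}\tag{1}$$
These families satisfy (Q2) by inspection. Put
$$\sigma_B=\prod_{\chi|_B\ne0}a_\chi\prod_{\chi\ne0,\ \chi|_B=0}u_\chi .$$
Then $\theta(\sigma_B)_{E/B}=1$, and multiplication by a high power of $\sigma_B$ makes any degree positive.

We will also use a cancellation rule. If $f\,\theta(\sigma_B)^N$ satisfies an instance of (Q2) with $J=B$, then so does $f$. Indeed, the leading coefficient in $t$ of the second factor is a nonzero scalar.

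**Lemma 2.** *For every finite $G$, we have $\theta(R)\subseteq Q$.*

*Proof.* Restricting to $P$ and applying $\Psi^K$ reduces (Q2) to the case $G=E$ and $K=1$. By cancellation we may assume that the degree is positive. By Lemma 1 it then suffices to treat monomials. Those containing some $c_\chi$ square to zero, so all their components vanish. The others are covered by (1). ∎

**Lemma 3.** *Theorem B(a) holds, via $f\mapsto f_{E/1}$. For positive $V$, the space $Q_V$ is spanned by monomials in the $\theta(a_\chi)$ and $\theta(u_\chi)$.*

*Proof.* Let $F_V$ be the space of forms in Theorem B(a). A form $F$ of degree $e$ vanishes to order at least $m$ at $l$ exactly when $\deg_tF(v+tl)\le e-m$. So (Q2) gives a map $Q_V\to F_V$. It is injective, since (Q2) and (Q1) recover every component from $f_{E/1}$.

Suppose first that $V=j+\chi_1+\dots+\chi_d$, with $j\in\mathbb Z$ and the $\chi_i$ nontrivial. We claim that the polynomials $F$ satisfying
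$$\deg_tF(v+tl)\le\#\{i:\chi_i(l)\ne0\}\qquad\text{for all }l\in E$$
are spanned by the subproducts of $\chi_1\cdots\chi_d$. This is a standard deletion–restriction argument; compare [PSS].

The subproducts satisfy the bounds, and if $d=0$ then $F$ is constant. Otherwise, by induction on the rank, $F$ agrees on the hyperplane $\chi_d=0$ with a combination of subproducts. Subtract that combination and divide by $\chi_d$. The quotient satisfies the bounds for $\chi_1,\dots,\chi_{d-1}$, so the claim follows by induction on $d$. Each subproduct of degree $\dim V$ is the $E/1$-component of a monomial of degree $V$ in the $a_{\chi_i}$ and $u_{\chi_i}$. This settles the positive case.

For general $V$, take $F\in F_V$ and $N$ large. By the positive case, for each $B\le E$ there is $g^B\in Q_{V+N\deg\sigma_B}$ with $E/1$-component $F\,\theta(\sigma_B)^N_{E/1}$. Put $f_{E/B}=(g^B)_{E/B}$, and define the remaining components by restriction.

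Injectivity gives $g^B\theta(\sigma_{B'})^N=g^{B'}\theta(\sigma_B)^N$. Taking $E/B$-components for all $B$ shows that $f\,\theta(\sigma_{B'})^N=g^{B'}$. By cancellation, $f$ satisfies (Q2). Finally, $f_{E/1}=F$. ∎

**Lemma 4.** *Let $\mathcal O$ be a valuation ring of a field containing $\operatorname{Pol}(E)$, with residue field $\kappa$. Let $B\le E$ be the annihilator of the subspace $E^*\cap\mathcal O$. Let $w\in(E/B)\otimes\kappa$ be the point defined by reduction of this subspace. If $V=\sum m_\chi\chi$ and $f\in Q_V$, then*
$$f_{E/1}\Big/\prod_{\chi|_B\ne0}\chi^{m_\chi}$$
*lies in $\mathcal O$ and has residue $f_{E/B}(w)$.*

*Proof.* Multiplying $f$ by $\theta(\sigma_B)$ changes neither expression. By Lemma 3 it therefore suffices to check $\theta(a_\chi)$ and $\theta(u_\chi)$. These cases follow from (1), since $1/\chi$ lies in the maximal ideal when $\chi|_B\ne0$. ∎

## 4. Arbitrary finite groups

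The classes in part (a) of the next lemma are geometric versions of Miller's "forerunners". Part (b) is related to the lifting arguments in [GM].

**Lemma 5.** *Let $K$ be a $p$-subgroup of $G$.*

(a) *For each actual representation $T$, there is $b\in R_{T-\dim T^K}$ with $b_K=1$.*

(b) *For each $z\in H^{\nu j}(WK;k)$, there is a homogeneous $x\in R$ with $x_K=z$, and with $x_J=0$ whenever $J$ is not subconjugate to $K$.*

*Proof.* On an invariant cycle, $\Psi^J$ discards the cells not fixed by $J$.

(a) Let $b$ be the sum of the fundamental cycles of the distinct $G$-translates of $S^{T^K}\subseteq S^T$. It is invariant. Distinct translates meet in smaller dimension, so $\Psi^Kb$ is the fundamental cycle of $S^{T^K}$.

(b) Take $T=m\rho$, and put $D=\nu\dim T^K$ and $i=D-\nu j$. Choose $m$ so that $i-1>D/2$. Every subgroup strictly containing $K$ has fixed sphere of dimension at most $D/2$. Hence the cells of $S^{T^K}$ of dimension at least $i-1$ have stabilizer exactly $K$.

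The part $C_D\to\dots\to C_{i-1}$ of $C(S^{T^K})$ therefore begins an injective resolution of $k$ over $WK$. So $z$ is represented by an invariant $i$-cycle $y$. Put $x=\sum_{g\in G/N_G(K)}gy$. Every cell of $gy$ has stabilizer $gKg^{-1}$, which gives both assertions. ∎

Let $\mathcal P$ denote the family of proper subgroups of the group under consideration. The geometric fixed points $\Phi^K H$ form a connective ring spectrum. Its $\pi_0$ is $k$ modulo the indices of the proper subgroups of $K$. So $\Phi^KH=0$ unless $K$ is a $p$-group, and in that case $\pi_0\Phi^KH=k$. The reduction to the Frattini quotient below is due to S. Kriz [Kr].

**Lemma 6.** *Let $P$ be a $p$-group with Frattini subgroup $F$, and let $x\in R_V(P)$.*

(a) *If $x_F=0$, then $\Phi^Px=0$.*

(b) *If $\dim V^P=0$ and $x_P\ne0$, then $\Phi^Px$ is a unit.*

(c) *If $P\ne1$, then $\pi_j\Phi^PH\ne0$ for every $j\ge0$.*

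*Proof.* Let $U$ be the sum of the nontrivial characters of $P/F$. Then $S^{\infty U}$ is a model for $\widetilde E\mathcal P$, so $\Phi^P$ is computed by inverting $a_U$. This inverts the Euler class of every nontrivial irreducible representation of $P$.

The maps $x\mapsto x_F$ and $x\mapsto x_P$ extend to the localization, with values in $H^*(P/F)[\chi^{-1}:\chi\ne0]$ and in $k$. In integer degrees, the localization is $\operatorname{colim}_m\widetilde H_*^{P/F}(S^{mU})$, and the first map is injective there by Lemma 1. Multiplying by units shows that it is injective in each degree. This proves (a).

In (b), $\Phi^Px$ is a nonzero element of $\pi_0\Phi^PH=k$. For (c), take a monomial of homological degree $j$ with at most one factor $c_\chi$. Its Borel image is nonzero. ∎

**Corollary 7.** *Every element of $\ker\theta$ is nilpotent.*

*Proof.* We may assume that $x\in\ker\theta$ is homogeneous. By Lemma 6(a), applied to a power of $x$, the class $\Phi^Px$ is nilpotent for each $p$-subgroup $P$. So all geometric fixed points of $H[x^{-1}]$ vanish. Hence $H[x^{-1}]=0$, and $x$ is nilpotent. ∎

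Let $b_{i,K}$ be the class of Lemma 5(a) for $T=V_i$, and put $s_K=\prod_ib_{i,K}$. Lemma 6(b) shows, on geometric fixed points, that
$$\bigwedge_K H/b_{i,K}=0\qquad\text{and}\qquad\bigwedge_K H/s_K=0.\tag{2}$$
Here $K$ ranges over all $p$-subgroups, and smash products are over $H$.

The next lemma, and the method of its proof, appear in [GM].

**Lemma 8.** *The subring $R^+$ of positive degrees is finitely generated. Hence so is $R[s_K^{-1}]=R^+[s_K^{-1}]$.*

*Proof.* For a compact $H$-module $X$, put
$$M_r(X)=\bigoplus_{m_1,\dots,m_r\ge0}\pi_*^G(S^{m_1V_1+\dots+m_rV_r}\wedge X).$$
We show by induction on $r$ that this is a finite module over $k[b_{i,K}:i\le r]$. For $r=0$ it is finite-dimensional.

Let $b=b_{r,K}$. The part of $M_r(X)/b$ with $m_r\ge1$ embeds in $M_r(X/b)$, and the quotient by this part is $M_{r-1}(X)$. By the graded Nakayama lemma, $M_r(X)$ is therefore finite if $M_r(X/b)$ is. Repeating this for all $K$ reduces to $X=0$, by (2). Finally, $R^+$ is a submodule of $M_n(H)$. ∎

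**Lemma 9 (gluing).** *The kernel of $R\to\prod_KR[s_K^{-1}]$ is nilpotent. There is a power $q$ of $p$ such that, whenever elements $y_K\in R[s_K^{-1}]$ agree in all $R[(s_Ks_{K'})^{-1}]$, the family $(y_K^q)$ comes from $R$.*

*Proof.* For a finite list $I$ of homogeneous elements, let $H_I$ be the finite localization of $H$ away from $\bigwedge_{s\in I}H/s$. Let $R_I$ be its $\Lambda$-graded homotopy ring. We have $H_{\{s\}}=H[s^{-1}]$, $H_I[s^{-1}]=H_{sI}$, and a homotopy pullback
$$H_{I\cup\{s\}}=H_I\times_{H_{sI}}H[s^{-1}].$$
By Mayer–Vietoris, $R_{I\cup\{s\}}\to R_I\times_{R_{sI}}R[s^{-1}]$ is onto. Its kernel is the image of the boundary map. That map is $R_{I\cup\{s\}}$-linear, and the kernel acts as zero on its source. So the kernel has square zero.

We prove both assertions for $R_I\to\prod_{s\in I}R[s^{-1}]$ by induction on $|I|$. The first follows at once. For the second, take a compatible family indexed by $I\cup\{s\}$, and lift a fixed $p$-power of its $I$-part to $R_I$. In $R_{sI}$, this lift and the same power of $y_s$ differ by an element of a fixed nilpotent ideal. A further fixed $p$-power makes them equal, and then they glue.

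For $I=\{s_K\}$ we have $H_I=H$, by (2). ∎

## 5. Proof of Theorem A

We use two standard results.

- **Quillen's theorem** [Q]. Let $W$ be a finite group. Consider a family of classes in $H^j(E;k)$, for the elementary abelian $p$-subgroups $E\le W$, compatible with restriction and conjugation. Some $p$-power of the family is restricted from $H^*(W;k)$.
- Let $A\subseteq A'$ be an integral extension of $\mathbb F_p$-algebras. Suppose that homomorphisms from $A'$ to algebraically closed fields are determined by their restrictions to $A$. Then every element of $A'$ has a $p$-power in $A$ [St, Tags 04DF and 0CNF].

Fix a $p$-subgroup $K$, and put $s=s_K$. Let $Q_s=Q[\theta(s)^{-1}]$, and let $A_s\subseteq Q_s$ be the image of $R[s^{-1}]$.

**Step 1: valuations.** For $V=j+\sum m_iV_i$, put $\tau^V=\prod\tau_i^{m_i}$, where the $\tau_i$ are indeterminates. Each section $P/J_0$ gives a ring map to a field,
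$$\pi:Q\to\operatorname{Frac}\bigl(\operatorname{Pol}(P/J_0)[\tau_1,\dots,\tau_n]\bigr),\qquad f\in Q_V\mapsto f_{P/J_0}\,\tau^V.$$
The exponent of $\tau$ and the polynomial degree together determine $V$. So these finitely many maps are jointly injective.

Let $\mathcal O$ be a valuation ring of this field that contains $\pi\theta(R)$ and in which $\pi\theta(s)$ is a unit. Apply Lemma 4 to $E=P/J_0$, and write $B=J/J_0$. We obtain a point $w$ of $P/J$ over the residue field. We also obtain a homomorphism $\varepsilon$ from $\Lambda/\mathbb Z$ to the multiplicative group of the field, such that
$$\pi(f)/\varepsilon(V)\in\mathcal O\quad\text{has residue}\quad f_{P/J}(w)\qquad(f\in Q_V).$$

For $f=\theta(b_{i,J})$ the residue is $1$, so $\varepsilon(V_i)\in\mathcal O$. For $f=\theta(b_{i,K})$ the element $\pi(f)$ is a unit, so $\varepsilon(V_i)^{-1}\in\mathcal O$. Thus every $\varepsilon(V)$ is a unit. It follows that $\pi(Q)\subseteq\mathcal O$, and that reduction is given by
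$$f\longmapsto\psi(V)\,f_{P/J}(w)\qquad(f\in Q_V)\tag{3}$$
for a character $\psi$ of $\Lambda/\mathbb Z$.

**Step 2: $Q_s$ is finite over $A_s$.** Consider the maps $\pi$ with $\pi\theta(s)\ne0$. They extend to $Q_s$ and are jointly injective there. By Step 1 and the valuative criterion, $\pi(Q_s)$ is integral over $\pi(A_s)$.

The latter ring is finitely generated by Lemma 8, and both lie in a finitely generated field. By finiteness of normalization, $\pi(Q_s)$ is a finite $A_s$-module. Hence so is $Q_s$.

**Step 3: $A_s$ separates points.** Let $\varphi:Q_s\to\Omega$ be a homomorphism to an algebraically closed field. Its kernel is prime, so it contains the kernel of some $\pi$. By Chevalley's extension theorem, $\varphi$ extends from $\pi(Q_s)$ to a place. So $\varphi$ has the form (3).

Suppose $\varphi$ and $\varphi'$ agree on $A_s$, with data $(P/J,w,\psi)$ and $(P'/J',w',\psi')$.

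1. Lemma 5(b) with $z=1$ shows that each of $J,J'$ is subconjugate to the other. By (Q1), we may assume $J=J'$.
2. Evaluating on $b_{i,J}$ gives $\psi(V_i)=\psi'(V_i)$ for all $i$. So $\psi=\psi'$.
3. Lemma 5(b) now gives $z|_{P/J}(w)=z|_{P'/J}(w')$ for every $z\in H^{\nu j}(WJ;k)$.
4. For $f\in Q_V$, condition (Q1) and Quillen's theorem show that a $p$-power of the family $(f_{P''/J})_{P''}$ comes from such a class $z$. Hence $f_{P/J}(w)=f_{P'/J}(w')$.

Thus $\varphi=\varphi'$. By the second result quoted above, every element of $Q_s$ has a $p$-power in $A_s$. Applying this to finitely many module generators gives one exponent that works for all elements.

**Step 4: gluing.** By Corollary 7 and Lemma 8, the localizations of $\ker\theta$ at $s_K$ and at $s_Ks_{K'}$ are nilpotent ideals. Lemma 9 then shows that $\ker\theta$ is nilpotent.

Let $f\in Q_V$. By Step 3 there are homogeneous $y_K\in R[s_K^{-1}]$ with $\theta(y_K)=f^{q_1}$, for a fixed $p$-power $q_1$. After raising to another fixed $p$-power, the $y_K$ agree on overlaps. Lemma 9 gives $x\in R$ such that $\theta(x)=f^q$ in every $Q_{s_K}$, with $q$ independent of $f$ and $V$.

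Since $\theta(s_K)_{P/K}=1$, all components of $\theta(x)$ and $f^q$ agree. Additivity of Frobenius handles inhomogeneous $f$. ∎

**Corollary 10 (integer coefficients).** *Let $V$ be a virtual complex representation.*

(a) *A class in $H_G^V(\mathrm{pt};\underline{\mathbb Z})$ is nilpotent if and only if $\theta$ kills its reduction at every prime.*

(b) *For each $p$ there is a $p$-power $q'$, independent of $V$, such that $f^{q'}$ comes from an integral class for every $f\in Q_V$.*

*Proof.* An integral class with zero restriction to the trivial group is killed by $|G|$, by transfer. In particular, $|G|$ kills all torsion.

(a) Necessity is clear. Conversely, the hypothesis and Theorem A make $x$ nilpotent modulo every prime. Its underlying degree is then zero, so $|G|x=0$. Some power of $x$ is divisible by $|G|$, and so the next power vanishes.

(b) The obstruction to lifting from $\mathbb Z/p^j$ to $\mathbb Z/p^{j+1}$ is a derivation, so it vanishes on $p$-th powers. Thus for $x\in R_V$, the class $x^{p^j}$ lifts to $\mathbb Z/p^{j+1}$. Its integral Bockstein is then $p^j$ times a $p$-power torsion class. This is zero once $p^j\ge|G|$. Now apply Theorem A. ∎

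## 6. Proof of Theorem B(b)

Let $E=(\mathbb Z/p)^r$ with $r\ge3$. Let $X_r$ be the blow-up of $\mathbb P^{r-1}$ at all its $\mathbb F_p$-points $L$, with hyperplane class $h$ and exceptional classes $e_L$. By Lemma 3,
$$Q_V=H^0(X_r,\delta(V)),\qquad \delta(V)=(\dim V)\,h-\sum_L(\dim V^L)\,e_L .$$
The map $\delta:\Lambda\to\operatorname{Pic}X_r$ has finite cokernel, because
$$\delta(\rho_E-p\rho_{E/L})=(p^r-p^{r-1})e_L\qquad\text{and}\qquad\delta(1)=h-\sum_L e_L.$$

By Theorem A, a non-nilpotent class of degree $V$ forces $\delta(V)$ to be effective. Conversely, if $\delta(V)$ is effective, there is a non-nilpotent class of degree $qV$. So *the degrees of the non-nilpotent classes span, under $\delta$, exactly the effective cone of $X_r$.*

Suppose $G$ surjects onto $E$, and $H_G^\star(\mathrm{pt};\underline k)$ is finitely generated modulo nilpotents. Its part with degrees in $RO(E)$ is $H_E^\star(\mathrm{pt};\underline k)$, by the chain model. This part is also finitely generated modulo nilpotents, by Gordan's lemma. The degrees of the squares of its non-nilpotent homogeneous generators then span the effective cone of $X_r$.

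So that cone is finitely generated, and hence so is its preimage under any rational linear map. We contradict this for $r=3$ with $p\ge5$, and for $r=9$. That suffices for the theorem.

**The case $r=3$, $p\ge5$.** The blow-up of $\mathbb P^2$ at the nine points $\{-1,0,1\}^2$ is an elliptic surface of positive Mordell–Weil rank. It contains infinitely many $(-1)$-curves, as shown by Totaro [T, §5]. Each spans an extremal ray of its effective cone. That cone is the preimage of the effective cone of $X_3$ under pullback, which is a contradiction.

**The case $r=9$, any $p$.** We show, for every $r\ge4$, that the effective cone of $\overline M_{0,r+1}$ is a linear preimage of that of $X_r$.

For $S\subseteq\{1,\dots,r\}$, let $\Delta_S$ be the subspace on which the coordinates $y_i$, $i\in S$, are equal. In Kapranov's blow-up model [Ka], divisor classes on $\overline M_{0,r+1}$ are tuples $(d;m_S)$ with $3\le|S|\le r-1$. Their sections are the forms $g(y_1,\dots,y_r)$ of degree $d$ that are invariant under translation along $(1,\dots,1)$ and vanish to order at least $m_S$ along each $\Delta_S$.

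Let $\mathbf 1_S\in\mathbb F_p^r$ be the indicator vector of $S$. Consider the Cremona transform
$$f(x)=(x_1\cdots x_r)^d\,g(1/x_1,\dots,1/x_r).$$
It identifies forms $g$ of degree $d$ with forms $f$ of degree $(r-1)d$ having degree at most $d$ in each variable. The latter condition says that $f$ vanishes to order at least $(r-2)d$ at each $\mathbf 1_{\{i\}}$. Translation invariance of $g$ says that $g$, equivalently $f$, vanishes to order at least $d$ at $(1,\dots,1)$.

For such a $g$, substitute $x=\mathbf 1_S+tb$ with $b$ generic. Homogeneity and translation invariance give $g(1/x)=t^{-d}g(z)$, where $z_i=t/x_i-t$. Explicitly,
$$z_i=\frac{-t^2b_i}{1+tb_i}\quad(i\in S),\qquad z_i=\frac1{b_i}-t\quad(i\notin S).$$
By translation invariance, the order of $g$ along $\{z_i=0:i\in S\}$ equals its order along $\Delta_S$. Hence
$$\operatorname{ord}_{\mathbf 1_S}f=(r-|S|-1)\,d+2\operatorname{ord}_{\Delta_S}g .$$

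All the conditions on $g$ have become vanishing conditions on $f$ at $\mathbb F_p$-points, with orders linear in $(d;m_S)$. Impose order $0$ at the remaining points. This defines a homomorphism $\iota:\operatorname{Pic}\overline M_{0,r+1}\to\operatorname{Pic}X_r$ with
$$H^0(\overline M_{0,r+1},D)\cong H^0(X_r,\iota D)\qquad\text{for all }D.$$

Castravet, Laface, Tevelev and Ugaglia [CLTU] proved that the pseudo-effective cone of $\overline M_{0,10}$ is not polyhedral, in every characteristic. This is the required contradiction. ∎

## 7. Proof of Theorem C

All representations and dimensions are now real, and $A$ is $\mathbb Z$ or $\mathbb F_p$. We use the following facts.

- A $G$-spectrum $X$ is slice $\ge n$ if and only if $\pi_i\Phi^KX=0$ whenever $i|K|<n$ [HY].
- Slices commute with restriction, and the $m|G|$-slice of $X$ is $\Sigma^{m\rho}H\underline\pi_{m\rho}X$ [U].

Put $\Gamma^KX=F(\widetilde E\mathcal P,X)^K$. Suspension by a virtual representation $U$ shifts both $\Phi^K$ and $\Gamma^K$ by $\dim U^K$. There is a fibre sequence
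$$\Gamma^KX\to X^K\to F(E\mathcal P_+,X)^K.\tag{4}$$
Its last term is a homotopy limit of spectra $X^J$ with $J<K$. By induction, if $\Gamma^JX$ is concentrated in negative degrees for all $J\le K$, then so is $X^K$.

The next lemma is formal; compare [W, GK2].

**Lemma 11.**

(a) *$X$ is slice $\le n$ if and only if $\pi_i\Gamma^KX=0$ whenever $i|K|>n$.*

(b) *The $n$-slice of $X$ is nonzero if and only if $\pi^K_{m\rho_K}X\ne0$ for some $K$ and $m$ with $m|K|=n$.*

*Proof.* (a) The $K$-spectrum $\Sigma^i\widetilde E\mathcal P$ is slice $\ge i|K|$, which gives necessity. Conversely, suppose $m|K|>n$. Then $\Gamma^J(\Sigma^{-m\rho_K}X)$ is concentrated in negative degrees for all $J\le K$. So $(\Sigma^{-m\rho_K}X)^K$ is too, which is the definition of slice $\le n$.

(b) A nonzero group gives a nonzero restriction of the slice. If all these groups vanish, the slice restricts to zero on every subgroup of order dividing $n$. It then receives no maps from $n$-dimensional slice cells or their suspensions. So it is both slice $\ge n$ and slice $\le n-1$, and hence zero. ∎

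The main input is the following homotopy type. Let $\Sigma'$ denote unreduced suspension.

**Lemma 12.** *For a $p$-group $K$ with $d=d(K)$,*
$$\widetilde E\mathcal P/K\ \simeq\ Z_d:=\bigwedge_{i=0}^{d-1}\Sigma'\Bigl(\coprod_{p^i}BC_p\Bigr).$$

*Proof.* The space $\widetilde E\mathcal P$ is inflated from the Frattini quotient. So assume $K$ is elementary abelian of rank $d\ge1$. Choose $L\le K$ of order $p$, and let $Z'$ be the space $\widetilde E\mathcal P$ for $K/L$. Its $J$-fixed points are equivalent to $S^0$ if $J$ is $K$ or a complement of $L$. They are contractible otherwise.

Let $Y=\coprod_ME(K/M)$, where $M$ runs over the $p^{d-1}$ complements of $L$. Checking fixed points shows that $Z'\wedge\Sigma'Y$ is a model of $\widetilde E\mathcal P$ for $K$.

The group $L$ acts trivially on $Z'$, and $K/L$ acts trivially on $Y/L=\coprod BC_p$. So the orbit space is $(Z'/K)\wedge\Sigma'(\coprod_{p^{d-1}}BC_p)$. Now induct on $d$. ∎

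Bredon cohomology with constant coefficients is the cohomology of the orbit space. So $\pi_{-j}\Gamma^KH\underline A=\widetilde H^j(Z_d;A)$. For $d\ge1$, the reduced mod $p$ Poincaré series of $Z_d$ is
$$\prod_{i=0}^{d-1}x\Bigl(\frac{p^i}{1-x}-1\Bigr)=\frac{x^{d+1}\prod_{i=1}^{d-1}(p^i-1+x)}{(1-x)^d}.\tag{5}$$
The reduced integral homology is finite $p$-torsion in each degree, because of the factor $\Sigma BC_p$. Consequently, for a $p$-group $K\ne1$:

- $\pi_{-j}\Gamma^KH\underline{\mathbb F}_p\ne0$ exactly when $j\ge d(K)+1$.
- The highest nonzero homotopy group of $\Gamma^KH\underline{\mathbb Z}$ is in degree $-d(K)-2$.

The spectrum $\Gamma^KH\underline A$ is a module over $\Phi^KH\underline A$. So both vanish if $A=\mathbb Z$ and $|K|$ is not a prime power, or if $A=\mathbb F_p$ and $K$ is not a $p$-group. For $K=1$, both are $HA$.

**Proof of (b).** For $K$ of prime-power order, $\Phi^KH\underline{\mathbb Z}$ is connective with nonzero $\pi_0$. By [HY], the stated minimum is therefore the largest $a$ with $\Sigma^VH\underline{\mathbb Z}\ge a$. By Lemma 11(a), the stated maximum is the smallest $b$ with $\Sigma^VH\underline{\mathbb Z}\le b$. The slices in degrees $a$ and $b$ are thus nonzero, and those outside $[a,b]$ vanish. ∎

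**Proof of (a).** For each subgroup $K$ of order dividing $n$, put
$$Y_K=\Sigma^{V-(n/|K|)\rho_K}H,\qquad y(K)=\dim V^K-n/|K|.$$
The $Y_K$ are compatible with restriction. By Lemma 11(b), we must decide whether some $\pi_0^KY_K$ is nonzero. If $n=\dim V$, take $K=1$.

Suppose $n<\dim V$, so that $y(1)>0$. If $y(K)>0$ for all $p$-subgroups of order dividing $n$, then every $Y_K$ is $1$-connective, and the slice vanishes. Otherwise, choose such a $p$-subgroup $K$ minimal with $y(K)\le0$. Then $K\ne1$, and $E\mathcal P_+\wedge Y_K$ is $1$-connective. By Lemma 6(c),
$$\pi_0^KY_K\cong\pi_{-y(K)}\Phi^KH\ne0 .$$

Suppose $n>\dim V$, so that $y(1)<0$. If $y(K)\le d(K)$ for all nontrivial $p$-subgroups of order dividing $n$, then every $\Gamma^KY_K$ is concentrated in negative degrees, and the slice vanishes. Otherwise, choose such a $K$ minimal with $y(K)\ge d(K)+1$. The last term of (4) for $Y_K$ is then concentrated in negative degrees. Hence
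$$\pi_0^KY_K\cong\pi_{-y(K)}\Gamma^KH\ne0.\qquad∎$$

**Example.** The last argument also identifies the upper slices of $\Sigma^VH\underline{\mathbb Z}$ for any nontrivial $p$-group $G$. Above the top slice degrees of all its proper restrictions, only degrees $m|G|$ occur. The slice there is $\Sigma^mH\underline M$, where $\underline M$ is concentrated at $G/G$ with value $\widetilde H^{\dim V^G-m}(Z_{d(G)};\mathbb Z)$.

These groups are modules over $\pi_0\Phi^GH\underline{\mathbb Z}=\mathbb F_p$, so their Poincaré series is (5) multiplied by $x/(1+x)$. For $C_2\times C_2$ this is $x^4/(1-x)^2$. The $4m$-slice of $\Sigma^nH\underline{\mathbb Z}$ therefore has value $\mathbb F_2^{\,n-m-3}$ in this range, in agreement with [Sl].

## References

- [BG] P. Balmer, M. Gallauer, *The geometry of permutation modules*, arXiv:2307.04398.
- [CLTU] A.-M. Castravet, A. Laface, J. Tevelev, L. Ugaglia, *Blown-up toric surfaces with non-polyhedral effective cone*, J. Reine Angew. Math. 800 (2023).
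- [DH] D. Dugger, C. Hazel, *The Bredon equivariant cohomology of a point for cyclic groups*, arXiv:2602.18680.
- [DV] B. Deng, M. Voineagu, *$RO(C_2\times C_2)$-graded cohomology ring of a point and applications*, arXiv:2502.00956.
- [F] Y. Fuhrmann, *Modular fixed points in equivariant homotopy theory*, preprint, 2025.
- [GK1] S. Ghosh, A. Kumar, *$RO(C_p\times C_p)$-graded cohomology of universal spaces and the coefficient ring*, arXiv:2603.10626.
- [GK2] S. Ghosh, A. Kumar, *Klein four slices of the representation suspensions of $H\underline{\mathbb F}_2$*, arXiv:2611.20547.
- [GM] J. O. Gómez, S. K. Miller, *Integral permutation twisted cohomology: one auspicious twist is all you need*, arXiv:2610.40602.
- [GS] B. Guillou, C. Slone, *The slices of quaternionic Eilenberg–Mac Lane spectra*, arXiv:2204.03127.
- [GY] B. Guillou, C. Yarnall, *The Klein four slices of $\Sigma^nH\underline{\mathbb F}_2$*, Math. Z. 295 (2020).
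- [HK] J. Holler, I. Kriz, *On $RO(G)$-graded equivariant "ordinary" cohomology where $G$ is a power of $\mathbb Z/2$*, arXiv:1506.00997.
- [HS] M. Hausmann, S. Schwede, *Representation-graded Bredon homology of elementary abelian 2-groups*, arXiv:2403.05355.
- [HY] M. Hill, C. Yarnall, *A new formulation of the equivariant slice filtration with applications to $C_p$-slices*, arXiv:1703.10526.
- [Ka] M. Kapranov, *Chow quotients of Grassmannians I*, Adv. Soviet Math. 16 (1993).
- [Kr] S. Kriz, *Notes on equivariant homology with constant coefficients*, Pacific J. Math. 309 (2020).
- [PSS] A. Postnikov, B. Shapiro, M. Shapiro, *Algebras of curvature forms on homogeneous manifolds*, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).
- [Q] D. Quillen, *The spectrum of an equivariant cohomology ring I*, Ann. of Math. 94 (1971).
- [Sl] C. Slone, *Klein four 2-slices and the slices of $\Sigma^{\pm n}H\underline{\mathbb Z}$*, arXiv, 2021.
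- [St] *The Stacks Project*.
- [T] B. Totaro, *Hilbert's fourteenth problem over finite fields, and a conjecture on the cone of curves*, arXiv:0808.0695.
- [U] J. Ullman, *On the slice spectral sequence*, Algebr. Geom. Topol. 13 (2013).
- [W] D. Wilson, *On categories of slices*, arXiv:1711.03472.
- [Y] C. Yarnall, *The slices of $S^n\wedge H\underline{\mathbb Z}$ for cyclic $p$-groups*, arXiv:1510.02077.
- [Z] D. Zhang, *Complete $RO$-graded Tambara functor of $H\underline{\mathbb Z}$ for cyclic groups*, arXiv:2610.37885.
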